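\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Exponential Localization of Linearly Edge Reinforced\\
Random Walks in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the linearly edge reinforced random walk on $\Z^2$ is positive
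recurrent for every initial weight $a$. Its environment decays exponentially,
with localization length at most $e^{C(1+a)}$. The same holds on every graph
that is at most two dimensional in a metric sense, and for the vertex
reinforced jump process. On these graphs this removes the hypothesis of small
weights from the theorem of Angel, Crawford and Kozma. For general graphs of
degree at most $K$, where some such hypothesis is necessary, we find the
optimal constant in their theorem.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph of bounded degree, with a starting vertex
$v_0$ and initial weights $a_e>0$. The {\bf linearly edge reinforced random
walk} (LRRW) of Coppersmith and Diaconis is the process $X$ which, at each
step, crosses an adjacent edge $e$ with probability proportional to $a_e$ plus
the number of earlier crossings of $e$ in either direction.

This process is a mixture of reversible Markov chains \cite{DF,MR1}: it has
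the law of a random walk in random conductances $(W_e)$. We write
$W_v=\sum_{e\ni v}W_e$ and $a_v=\sum_{e\ni v}a_e$, and normalize so that
$W_{v_0}=1$. The LRRW is {\bf positive recurrent} if $\sum_eW_e<\infty$ a.s.
In that case $W$ can be read off the trajectory, so its law is unique.

Angel, Crawford and Kozma \cite{ACK} proved that for each $K$ there is an
$a_0(K)>0$ such that, on every graph of degree at most $K$, the LRRW with
initial weights below $a_0(K)$ is positive recurrent and has exponentially
decaying conductances. Sabot and Tarr\`es \cite{ST} obtained localization for
small weights by relating the walk to the supersymmetric $H^{2|2}$ model and
using the work of Disertori and Spencer \cite{DS}. A third proof is in
\cite{CZ}. A restriction on the weights is needed in general, since large
weights give transience on non-amenable graphs \cite{ACK} and on $\Z^d$ for
$d\ge3$ \cite{DST}.

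On $\Z^2$ localization has long been expected for all weights. Merkl and
Rolles \cite{MR2} proved a power law upper bound on the conductances, and
Sabot and Zeng \cite{SZ} deduced recurrence for every constant weight $a$. For
the vertex reinforced jump process see \cite{BHS,Sab,KP}. Poudevigne
\cite{Pou} extended recurrence to all recurrent networks. The known powers are
small when $a$ is large, and do not make the conductances summable. As far as
we know, even positive recurrence on $\Z^2$ has remained open for large $a$.
We prove it for the following class of graphs.

\begin{definition*}
$G$ is {\bf at most two dimensional}, with constant $K$, if $V$ carries a
metric $\rho$, with closed balls $B(x,r)$, such that
\begin{enumerate}
\item[(i)] neighbors are at distance at most $1$, and $|B(x,1)|\le K$ for all
$x$;
\item[(ii)] for $1\le r\le R$, a subset of a ball of radius $R$ whose points
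are at mutual distances greater than $r$ has at most $K(R/r)^2$ elements.
\end{enumerate}
\end{definition*}

Examples are $\Z^2$, all periodic planar lattices, their versions with edges
of bounded range, and the slabs $\Z^2\times\{1,\dots,m\}$. Every connected
subgraph inherits the property, with the restricted metric and the same $K$.

\begin{theorem}\label{T:rec}
If $G$ is at most two dimensional and $\sup_ea_e<\infty$, then the LRRW on $G$
is positive recurrent.
\end{theorem}

The quantitative statement is as follows.

\begin{theorem}\label{T:decay}
Let $G$ be at most two dimensional with constant $K$, and let $a_e\le a$ for
all $e$. Then for every edge $e$ and either endpoint $x$ of $e$,
\[
\E W_e^{1/4}\le C(a,a_{v_0})\,e^{-\rho(v_0,x)/\xi},
\qquad \xi=e^{C(K)(1+a)}.
\]
\end{theorem}

In particular the walk is within distance $O(\log n)$ of $v_0$ at time $n$
(Corollary~\ref{C:disp}). A localization length exponential in $a$ is what the
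scaling theory of localization \cite{AALR} predicts on $\Z^2$. We prove only
the upper bound.

\subsection{General graphs}

Our second result identifies the best value of $a_0(K)$. Put
\[
\lambda(a)=\frac{\Gamma(\frac a2+\frac14)^2}
{\Gamma(\frac a2)\,\Gamma(\frac a2+\frac12)} .
\]
Since $\Gamma'/\Gamma$ is strictly concave, $\lambda$ is strictly increasing,
and it maps $(0,\infty)$ onto $(0,1)$. For $K\ge3$ let $a^*(K)$ solve
$(K-1)\lambda(a)=1$.

\begin{theorem}\label{T:degree}
If $G$ has degrees at most $K$ and $\sup_ea_e<a^*(K)$, then the LRRW on $G$ is
positive recurrent. No larger constant has this property.
\end{theorem}

Here $a^*(3)\approx0.233$, and $Ka^*(K)\to2\sqrt\pi/\Gamma(\frac14)^2$. The
number $a^*(K)$ is Pemantle's critical value for the $K$-regular tree
\cite{Pem}, so the second sentence of the theorem is due to him. The first
says that no graph of degree at most $K$ has a smaller threshold than the
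tree. Its proof, in \S\ref{S:degree}, is a short expansion over simple paths
of the kind used in \cite{DS,ST,CZ}, arranged so that no constant is lost at
each step.

\subsection{The vertex reinforced jump process}

Given rates $J_e>0$, the vertex reinforced jump process (VRJP) jumps from $i$
to a neighbor $j$ at rate $J_{ij}(1+L_j)$, where $L_j$ is the time spent at
$j$ so far. Its \emph{jump chain} is the sequence of vertices it visits.
Theorems~\ref{T:rec} and~\ref{T:decay} will be derived from the next result.

\begin{theorem}\label{T:VRJP}
Let $G$ be at most two dimensional with constant $K$. Let the $J_e$ be
independent and positive, with $\E J_e^2\le b^2$ for some $b\ge1$. There is a
random field $u$ with $u_{v_0}=0$ such that, given $J$, the jump chain has the
law of the random walk in the random conductances
$\hW_{ij}=J_{ij}e^{u_i+u_j}$, and
\begin{equation}\label{E:main}
\E e^{u_x/2}\le2e^{-\rho(v_0,x)/\xi},\qquad \xi=e^{C(K)b}.
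\end{equation}
Moreover $\sum_e\hW_e<\infty$ a.s.
\end{theorem}

On a finite graph, $u$ is the field of the $H^{2|2}$ model pinned at $v_0$.
Thus \eqref{E:main} gives exponential localization for that model in two
dimensions at every temperature, uniformly in the volume.

We rely on the following representation, due to Sabot and Tarr\`es and to
Sabot, Tarr\`es and Zeng. We view $J$ as a symmetric matrix vanishing off the
edges. Our $\beta$ is twice that of \cite{STZ}.

\begin{theorem}[\cite{ST,STZ}]\label{T:rep}
Let $G$ be finite and connected and fix the rates $J$. For $\beta\in\R^V$ let
$H=\diag(\beta)-J$, and write $H>0$ if $H$ is positive definite.
\begin{enumerate}
\item[(a)] The measure
$\nu_J(d\beta)=(2\pi)^{-|V|/2}\,\mathbf 1\{H>0\}\,
e^{-\langle1,H1\rangle/2}(\det H)^{-1/2}\,d\beta$
is a probability measure. Under it, for $t_i\ge0$,
\begin{equation}\label{E:laplace}
\E e^{-\frac12\sum_it_i\beta_i}
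=\prod_{\{i,j\}\in E}e^{-J_{ij}(\sqrt{(1+t_i)(1+t_j)}-1)}
\prod_i(1+t_i)^{-1/2}.
\end{equation}
\item[(b)] The field defined by $e^{u_x}=H^{-1}(v_0,x)/H^{-1}(v_0,v_0)$ is
independent of $H^{-1}(v_0,v_0)$. Its density on $\{u_{v_0}=0\}$ is
\begin{equation}\label{E:density}
(2\pi)^{-(|V|-1)/2}\,e^{-\sum_iu_i}\,
e^{-\sum_{\{i,j\}\in E}J_{ij}(\cosh(u_i-u_j)-1)}
\Big(\sum_{\mathcal T}\prod_{e\in\mathcal T}\hW_e\Big)^{1/2},
\end{equation}
where $\mathcal T$ runs over spanning trees. The jump chain has the law of the
random walk in the random conductances $\hW$.
\item[(c)] If the $J_e$ are chosen independently with laws
$\mathrm{Gamma}(a_e,1)$, then the averaged law of the jump chain is that of
the LRRW.
\end{enumerate}
\end{theorem}

\subsection{The method and its sources}

Revealing $\beta_k$ and taking a Schur complement removes the vertex $k$ from
the graph. This acts on the rates as a random star--mesh transformation.
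Poudevigne \cite{Pou} studied the resulting effective weights and showed that
their mean is at most the effective conductance. Our main point is that the
loss can be bounded from below. An exact identity (Lemma~\ref{L:loss}) shows
that wherever a current flows, removing vertices lowers the expected
conductance. In two dimensions the losses at different scales are comparable,
so the conductance of an annulus tends to $0$ with its size. This is the
mechanism proposed for disordered conductors in \cite{AALR}. A finite volume
criterion, in the spirit of \cite{ASFH}, then gives exponential decay.

The work was prompted by OpenAI's proof \cite{OAI} of exponential decay in the
planar $O(n)$ models for $n\ge3$; see \cite{DHY} for another proof for the
Heisenberg model. The argument of \cite{OAI} also consists of an annulus
estimate of order $1/\log R$ followed by a sum over coarse paths. The
antisymmetric expression in \eqref{E:anti} below is the counterpart of its
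commutator of two rotations. That proof uses bounded spins and sign clusters,
which are not available here, and we use none of its estimates. The use of
Cauchy--Schwarz in \eqref{E:CS}, to separate a product that stays under
control from one that is small, follows \cite{ACK}.

\subsection{Notations}

Constants $c,C>0$ depend only on $K$ unless stated otherwise, and may change
from line to line. An \emph{$r$-net} is a maximal set of vertices at mutual
distances greater than $r$. The balls of radius $r$ around its points cover
$V$. Taking $r=1$ shows that $|B(x,R)|\le K^2R^2$ for $R\ge1$. We write
\[
U(x,r)=B(x,5r)\setminus B(x,r).
\]
Graph distance is denoted by $\dist$. For a vector $\mu\ge0$ we put
$|\mu|=\sum_i\mu_i$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

A \emph{network} is a finite connected graph with rates $J$. For functions on
its vertices, let
\begin{gather*}
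\Delta f(i)=\sum_jJ_{ij}(f(j)-f(i)),\qquad
[f,g](i)=\sum_jJ_{ij}(f(j)-f(i))(g(j)-g(i)),\\
\cE(f,g)=\tfrac12\sum_i[f,g](i)=-\sum_if(i)\Delta g(i),\qquad \cE(f)=\cE(f,f).
\end{gather*}
We will use the product rule
\begin{equation}\label{E:product}
\Delta(fg)=f\Delta g+g\Delta f+[f,g].
\end{equation}

\section{Removing Vertices}\label{S:remove}

Until \S\ref{S:infinite} the graph is finite and, given $J$, the field $\beta$
has law $\nu_J$. This section collects known properties of $\nu_J$
\cite{STZ,SZ,LW,SZ2}. The proofs are short, so we include them.

Let $H_U$ be the restriction of $H$ to $U\times U$, and extend $H_U^{-1}$ by
zero. Since $H_U>0$ and $J\ge0$, the Neumann series converges, and
$H_U^{-1}(x,y)$ is the sum of
\[
\prod_{l=1}^kJ_{x_{l-1}x_l}\Big/\prod_{l=0}^k\beta_{x_l}
\]
over all paths $x=x_0,\dots,x_k=y$ in $U$. In particular
$0\le H_U^{-1}\le H^{-1}$ entrywise. The \emph{inner weight} of a path is the
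same expression with $\beta_{x_0}$ and $\beta_{x_k}$ omitted.

For $U\subsetneq V$ and distinct $i,j\notin U$, let $J^U_{ij}$ be the total
inner weight of the paths from $i$ to $j$ whose interior vertices lie in $U$.
Then $J^U$ is a network on $V\setminus U$, which we say is obtained by
\emph{removing} $U$. We denote its energy by $\cE^U$. The Schur complement of
$H$ on $V\setminus U$ has the form $\diag(\beta^U)-J^U$, and its inverse is
the restriction of $H^{-1}$ to $V\setminus U$. Removing two sets in succession
is the same as removing their union.

\begin{lemma}\label{L:basic}
Fix a network $J$ and a set $U\subsetneq V$.
\begin{enumerate}
\item[(a)] Given $(\beta_i)_{i\in U}$, the field $\beta^U$ has law
$\nu_{J^U}$.
\item[(b)] If $D=\sum_jJ_{kj}>0$, then $1/\beta_k$ has the law of the first
zero of $1+\mathsf B_t-Dt$, where $\mathsf B$ is a standard Brownian motion.
Its mean is $D^{-1}$ and its variance is $D^{-3}$.
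\item[(c)] Let $\mu\ge0$ be a vector that vanishes on $U$ and is a function of
$(\beta_i)_{i\in U}$. Given $(\beta_i)_{i\in U}$, on the event $\mu\ne0$, the
ratio $\langle\mu,H^{-1}\mu\rangle/|\mu|^2$ has the law of $\zeta^{-2}$, where
$\zeta$ is a standard Gaussian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H'$ be the Schur complement for $U=\{k\}$. Then $H>0$ if and only if
$\beta_k>0$ and $H'>0$, and
\[
\det H=\beta_k\det H',\qquad
\langle1,H1\rangle=\langle1,H'1\rangle+(\beta_k-D)^2/\beta_k .
\]
The map $\beta\mapsto(\beta_k,\beta^{\{k\}})$ has Jacobian $1$. So the density
factorizes, which gives (a) for one vertex and then for any $U$ by induction.
It also shows that $1/\beta_k$ has density
$(2\pi t^3)^{-1/2}e^{-(1-Dt)^2/2t}$, which is (b).

By (a), it suffices to prove (c) for $U=\emptyset$. Add a vertex $*$, joined to
each $i$ with rate $t\mu_i$, and call the new matrix $H^+$. With
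$y=\beta_*-t^2\langle\mu,H^{-1}\mu\rangle$ we have $\det H^+=y\det H$ and
\[
\langle1,H^+1\rangle=\langle1,H1\rangle+y+t^2\langle\mu,H^{-1}\mu\rangle-2t|\mu|.
\]
The measure on the larger graph has mass one. Integrating over $y>0$ gives
$\E e^{-t^2\langle\mu,H^{-1}\mu\rangle/2}=e^{-t|\mu|}$ for all $t>0$, and this
identifies the law.
\end{proof}

We need two more facts. First, multiplying \eqref{E:density} by $e^{u_x}$ and
passing to the field $u-u_x$ gives the density with $x$ in place of $v_0$.
Hence
\begin{equation}\label{E:ward}
\E e^{u_x}=1.
\end{equation}
Second, suppose that the rates are independent. By the \emph{data in} a set $U$
we mean the $\beta_i$ for $i\in U$, together with the rates of the edges that
meet $U$. By \eqref{E:laplace}, the data in several sets are independent
whenever the sets are disjoint and no edge joins two of them.

\section{Exponential Decay on Finite Graphs}\label{S:finite}

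In this section and the next, $G$ is finite and satisfies the hypotheses of
Theorem~\ref{T:VRJP}, as do the rates. Our goal is \eqref{E:main}. The quantity
that has to be small is the effective weight across an annulus,
\[
w(z,R)=\sum_{i\in B(z,R)}\ \sum_{j\notin B(z,5R)}J^{U(z,R)}_{ij}.
\]
For $R\ge1$ it is a function of the data in $U(z,R)$.

Fix $x\in V$, $R\ge1$ and an $R$-net $\cZ$. Assign to each vertex $y$ a point
$z(y)\in\cZ\cap B(y,R)$, and let $n=\lfloor\rho(v_0,x)/7R\rfloor$. We cut a path
from $v_0$ to $x$ as follows. Put $z_0=z(v_0)$. Given $z_{j-1}$, go to the last
visit of the path to $B_{j-1}:=B(z_{j-1},R)$. Let $y_j$ be the first vertex
after that visit which lies outside $B(z_{j-1},5R)$, and put $z_j=z(y_j)$.

We have $\rho(z_{j-1},z_j)\le7R$, so $x\notin B(z_{j-1},5R)$ for $j\le n$, and
$z_0,\dots,z_n$ are well defined. After its last visit to $B_{j-1}$ the path
stays in
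\[
V_j=V\setminus(B_0\cup\dots\cup B_{j-1}).
\]
Since $y_j\in V_j\cap B_j$, the points $z_j$ are distinct.

Now fix a sequence $\mathbf z=(z_0,\dots,z_n)$ of distinct points of $\cZ$, with
$z_0=z(v_0)$ and steps of length at most $7R$. For $i\in V_{j-1}\cap B_{j-1}$
and $y\in(V_j\cap B_j)\setminus B(z_{j-1},5R)$, let $P_j(i,y)$ be the total
inner weight of the paths from $i$ to $y$ with interior in
$V_j\cap U(z_{j-1},R)$. All other entries of $P_j$ are zero. The decomposition
above gives
\begin{equation}\label{E:expand}
H^{-1}(v_0,x)\le\sum_{\mathbf z}\Xi(\mathbf z),\qquad
\Xi(\mathbf z)=\big\langle\delta_{v_0},
H_{V_0}^{-1}P_1H_{V_1}^{-1}\cdots P_nH_{V_n}^{-1}\delta_x\big\rangle .
\end{equation}
To turn $\Xi$ into a product of numbers, set
\[
p_0=\delta_{v_0},\quad p_j=P_j^{\mathsf T}1,\qquad
\mu_n=\delta_x,\quad \mu_{j-1}=P_jH_{V_j}^{-1}\mu_j,\qquad
Q_j=\frac{\langle p_j,H_{V_j}^{-1}\mu_j\rangle}{|p_j|\,|\mu_j|},
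\]
with $0/0=0$. Then $\Xi=Q_0|\mu_0|$ and $|\mu_{j-1}|=Q_j|p_j||\mu_j|$. Also
$|p_j|\le w(z_{j-1},R)$ for $j\ge1$. Therefore, for $s>0$,
\begin{equation}\label{E:CS}
\E\,\Xi(\mathbf z)^s\le
\Big(\E\prod_{j=0}^nQ_j^{2s}\Big)^{1/2}
\Big(\E\prod_{j=0}^{n-1}w(z_j,R)^{2s}\Big)^{1/2}.
\end{equation}
The two factors are controlled by the following two lemmas.

\begin{lemma}\label{L:Q}
For every such sequence $\mathbf z$,
$\ \E\prod_{j=0}^nQ_j^{1/4}\le2^{n+1}$.
\end{lemma}

\begin{lemma}\label{L:annulus}
For every $o\in V$, $\eps\in(0,1)$ and $R\ge e^{C(b+1/\eps)}$, we have
$\E w(o,R)\le\eps$.
\end{lemma}

The bound in Lemma~\ref{L:Q} does not depend on $R$. For this reason it is
enough that $\E w$ be smaller than a constant, and no power of $R$ is needed.
Lemma~\ref{L:annulus} is proved in \S\ref{S:annulus}.

\begin{proof}[Proof of Lemma~\ref{L:Q}]
Condition on $J$, and put $V_{n+1}=\emptyset$. Since $H_{V_j}^{-1}\le H^{-1}$
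entrywise and $H^{-1}$ is positive definite,
\[
Q_j^2\le\frac{\langle p_j,H^{-1}p_j\rangle}{|p_j|^2}\cdot
\frac{\langle\mu_j,H^{-1}\mu_j\rangle}{|\mu_j|^2}.
\]
The vector $\mu_j$ vanishes on $V_{j+1}$ and is a function of $\beta$ on that
set. For $j\ge1$ the same is true of $p_j$ and the larger set
$V_{j+1}\cup U(z_{j-1},R)$. It is also true of $p_0$ and $V_1$. Apply
Lemma~\ref{L:basic}(c) to each factor. By the tower property and
Cauchy--Schwarz,
\[
\E\big[Q_j^{1/4}\bigm|(\beta_i)_{i\in V_{j+1}}\big]\le\E|\zeta|^{-1/2}
=\frac{\Gamma(1/4)}{2^{1/4}\sqrt\pi}<2 .
\]
The variables $Q_{j+1},\dots,Q_n$ are functions of $\beta$ on $V_{j+1}$, so we
may integrate $Q_0,Q_1,\dots,Q_n$ in this order.
\end{proof}

\begin{proof}[Proof of \eqref{E:main} for finite graphs]
Let $q=\lceil121K\rceil$, $s=1/(2q)$ and $\eps=(4q)^{-2q}$. Take $R=e^{Cb}$
large enough for Lemma~\ref{L:annulus}. A ball of radius $11R$ contains at most
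$q$ points of $\cZ$. So there are at most $q^n$ sequences $\mathbf z$, and
$\cZ$ can be colored with $q$ colors so that points of the same color are more
than $11R$ apart. The variables $w(z,R)$ of one color are independent. As the
$z_j$ are distinct, H\"older's inequality over the colors gives
\[
\E\prod_{j=0}^{n-1}w(z_j,R)^{1/q}\le\eps^{n/q}.
\]
Since $2s\le1/4$, Lemma~\ref{L:Q} and Jensen's inequality give
$\E\prod_jQ_j^{2s}\le2^{n+1}$. By \eqref{E:expand}, the subadditivity of
$t\mapsto t^s$ and \eqref{E:CS},
\[
\E H^{-1}(v_0,x)^s\le q^n\,2^{(n+1)/2}\eps^{sn}\le2^{1-n}.
\]
By Theorem~\ref{T:rep}(b) and Lemma~\ref{L:basic}(c), the left side equals
$\E e^{su_x}\,\E|\zeta|^{-2s}$, which is at least $\E e^{su_x}$. Finally,
\eqref{E:ward} gives $\E e^{su_x}\le1$, and with H\"older's inequality it gives
\[
\E e^{u_x/2}\le(\E e^{su_x})^{1/(2-2s)}\le(\E e^{su_x})^{1/2}
\le2\cdot2^{-\rho(v_0,x)/14R}.
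\]
This is \eqref{E:main} with $\xi=21R$.
\end{proof}

\section{The Conductance of an Annulus}\label{S:annulus}

We first estimate how much energy is lost when one set is removed from an
arbitrary network. We then apply the estimate at a sequence of scales.

\subsection{Removing vertices loses energy}

\begin{lemma}\label{L:loss}
Fix a network $J$ and a set $U\subsetneq V$.
\begin{enumerate}
\item[(a)] For every $f$ we have $\E\,\cE^U(f)\le\cE(f)$. If $|f|\le1$, then
$\|\cE^U(f)\|_2\le\cE(f)+8$.
\item[(b)] Suppose that $\Delta h=0$ on $U$, and let
$\delta=\cE(h)-\E\,\cE^U(h)$. If $f$ and $g$ vanish outside $U$ and
$|f|,|g|\le1$, then
\[
\Big|\sum_if(i)\,[h,g](i)\Big|\le C\sqrt\delta\,\big(1+\cE(f)+\cE(g)\big),
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{lemma}

The first inequality in (a) is essentially the comparison in \cite{Pou}. Part
(b) is the new ingredient.

\begin{proof}
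Remove the vertices $k_1,k_2,\dots$ of $U$ one at a time. Consider the network
just before $k_n$ is removed. Let $D_n$ be its total rate at $k_n$, and let
$1/T_n$ be the diagonal entry at $k_n$ of the current Schur complement. Let
$\Delta_nf$ and $[f,g]_n$ be the values of $\Delta f$ and $[f,g]$ at $k_n$ in
this network. Put $\eta_n=D_nT_n-1$, and let $\E_n$ denote expectation given
$T_1,\dots,T_{n-1}$. By Lemma~\ref{L:basic},
\begin{equation}\label{E:noise}
\E_n\eta_n=0,\qquad \E_n\eta_n^2=1/D_n=\E_nT_n .
\end{equation}

The removal deletes the edges at $k_n$, and adds to the rate of each pair
$\{i,j\}$ the product of $T_n$ and the rates of $\{i,k_n\}$ and $\{k_n,j\}$. So
it changes the energy of a pair of functions $f,g$ by
\[
-[f,g]_n+T_n\big(D_n[f,g]_n-\Delta_nf\,\Delta_ng\big)
=\eta_n[f,g]_n-T_n\,\Delta_nf\,\Delta_ng .
\]
Define
\[
A(f,g)=\sum_nT_n\,\Delta_nf\,\Delta_ng,\qquad
N(f,g)=\sum_n\eta_n[f,g]_n,\qquad
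M(f)=\sum_n\eta_n\Delta_nf,
\]
and $A(f)=A(f,f)\ge0$. Summing over $n$ gives, for all $f$ and $g$,
\begin{equation}\label{E:balance}
\cE^U(f,g)+A(f,g)=\cE(f,g)+N(f,g).
\end{equation}

All these variables are in $L^2$. Indeed, step $n$ raises the total rate of the
network by at most $T_nD_n^2$, and $\E_n(T_nD_n^2)^2=D_n^2+D_n$. By induction
$D_n$ and $T_nD_n^2$ are in $L^2$, while $|\Delta_nf|$ and $|[f,g]_n|$ are at
most constant multiples of $D_n$. By \eqref{E:noise}, $M$ and $N$ have mean
zero, and
\begin{equation}\label{E:cov}
\E N(f,f)^2=\E\sum_nT_n[f,f]_n^2,\qquad
\E\big[M(f)N(h,g)\big]=\E\sum_nT_n\,\Delta_nf\,[h,g]_n .
\end{equation}

\paragraph{Moment estimates.}
Taking expectations in \eqref{E:balance} gives
$\E\,\cE^U(f)+\E A(f)=\cE(f)$. Now let $|f|\le1$. By \eqref{E:product},
$[f,f]_n=\Delta_n(f^2)-2f(k_n)\Delta_nf$. Hence
\[
\E N(f,f)^2\le2\E A(f^2)+8\E A(f)\le2\cE(f^2)+8\cE(f)\le16\,\cE(f).
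\]
Together with \eqref{E:balance} this yields
\begin{equation}\label{E:second}
\|\cE^U(f)+A(f)\|_2\le\cE(f)+8 .
\end{equation}
Both terms on the left are non-negative, so (a) follows.

By Lemma~\ref{L:basic}(b) we may construct all the $T_n$ from one Brownian
motion. Take $\tau_0=0$, let $\tau_n$ be the first zero after $\tau_{n-1}$ of
$1+\mathsf B_t-\mathsf B_{\tau_{n-1}}-D_n(t-\tau_{n-1})$, and let
$T_n=\tau_n-\tau_{n-1}$. Then
$\eta_n=\mathsf B_{\tau_n}-\mathsf B_{\tau_{n-1}}$. Thus $M(f)$ is a Brownian
integral with total quadratic variation $A(f)$. The Burkholder--Davis--Gundy
inequality and \eqref{E:second} give, for $|f|\le1$,
\begin{equation}\label{E:fourth}
\|M(f)\|_4^2\le C\|A(f)\|_2\le C(\cE(f)+8).
\end{equation}

\paragraph{The identity.}
Let $f,g,h$ be as in (b), and let $\Theta=\sum_if(i)[h,g](i)$. Since
$f\Delta h=0$, the product rule gives
\begin{equation}\label{E:anti}
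\Theta=\cE(g,hf)-\cE(f,hg).
\end{equation}
The functions $f$ and $g$ vanish outside $U$, so
$\cE^U(f,\cdot)=\cE^U(g,\cdot)=0$. Moreover $\cE(h,f)=\cE(h,g)=0$. So
\eqref{E:balance} gives
\[
\Theta=\E\big[A(g,hf)-A(f,hg)\big],\qquad
N(h,f)=A(h,f),\qquad N(h,g)=A(h,g).
\]
Expand $\Delta_n(hf)$ and $\Delta_n(hg)$ by the product rule. The two terms
$h(k_n)\Delta_nf\,\Delta_ng$ cancel. The terms containing $[h,f]_n$ and
$[h,g]_n$ are evaluated by \eqref{E:cov}. We obtain
\begin{align*}
\Theta={}&\E\sum_nT_n\,\Delta_nh\,\big(f(k_n)\Delta_ng-g(k_n)\Delta_nf\big)\\
&+\E\big[M(g)A(h,f)\big]-\E\big[M(f)A(h,g)\big].
\end{align*}
Every term now contains $\Delta_nh$, and $\E A(h)=\delta$. By Cauchy--Schwarz,
the first line is at most $\sqrt\delta\,(\cE(f)^{1/2}+\cE(g)^{1/2})$ in
absolute value. Since $|A(h,f)|\le A(h)^{1/2}A(f)^{1/2}$, H\"older's inequality
and \eqref{E:fourth} give
\[
\big|\E[M(g)A(h,f)]\big|\le\|M(g)\|_4\,\sqrt\delta\,\|A(f)\|_2^{1/2}
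\le C\sqrt\delta\,(\cE(f)+8)^{1/2}(\cE(g)+8)^{1/2}.
\]
The last term is bounded in the same way, and (b) follows.
\end{proof}

\subsection{A sequence of networks}

Fix $o\in V$ and $R\ge1$, and let $U_*=U(o,R)$. We remove parts of $U_*$ in
stages, in a way that keeps the range of the rates under control.

Let $r_n=20^n$ and let $\cZ_n$ be an $r_n$-net. For each $n$, give the points of
$\cZ_n$ uniform labels in $[0,1]$, independently of each other and of
everything else. Call $z\in\cZ_n$ \emph{selected} if its label is the smallest
in $\cZ_n\cap B(z,17r_n)$. Each point is selected with probability at least
$c$. The balls $B(z,8r_n)$ around selected points are more than $r_n$ apart.
Put
\[
S_0=\emptyset,\qquad
S_{n+1}=S_n\cup\bigcup_{z\in\cZ_n\text{ selected}}\big(U_*\cap B(z,8r_n)\big).
\]
\emph{Network $n$} is the network $J^{S_n}$, and $\cE_n$ is its energy. It
always contains $o$. Functions on $V$ are regarded as functions on network $n$
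by restriction. Let $\cF_n$ be generated by $J$, the labels of levels below
$n$, and $\beta$ on $S_n$. Given $\cF_n$ and all the labels, $\beta^{S_n}$ has
law $\nu_{J^{S_n}}$. So Lemma~\ref{L:loss} applies to network $n$ under this
conditioning.

We claim that
\begin{equation}\label{E:range}
\text{a path with endpoints outside $S_n$ and interior in $S_n$ has diameter at
most $r_n$.}
\end{equation}
For $n=0$ such a path is a single edge. For the inductive step, cut the path at
its visits to $S_{n+1}\setminus S_n$. The pieces have diameter at most $r_n$,
so all the cut points, if there are any, lie in a single selected ball. The
path then has diameter at most $18r_n$, which proves \eqref{E:range}. In
particular the edges of network $n$ have length at most $r_n$.

For $x\in V$ and $r\ge1$, the conductance of $U(x,r)$ in network $n$ is
\[
\kappa_n(x,r)=\min\big\{\cE_n(\phi)\ :\ \phi:V\to[0,1],\
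\phi=1\text{ on }B(x,r),\ \phi=0\text{ outside }B(x,5r)\big\}.
\]
Minimizers will always be chosen $\cF_n$-measurably. By truncation, the
constraint $0\le\phi\le1$ does not affect the minimum. Hence a minimizer is
harmonic for network $n$ on $U(x,r)\setminus S_n$.

Call $(x,r)$ \emph{admissible} if $U(x,r)\subset U_*$, and let
\[
\sigma_n=\sup\{\E\kappa_n(x,r):(x,r)\text{ admissible},\ r\ge r_n\},
\]
with $\sup\emptyset=0$. If $\phi$ is a minimizer for $\kappa_n(o,R)$, then
$\cE^{U_*}(\phi)=w(o,R)$. Removing the rest of $U_*$ and using
Lemma~\ref{L:loss}(a), we get
\begin{equation}\label{E:wsigma}
\E w(o,R)\le\E\kappa_n(o,R)\le\sigma_n\qquad\text{whenever }r_n\le R .
\end{equation}

For a first bound on $\kappa_n(x,r)$, take a deterministic $\phi$ with Lipschitz
constant $1/(4r)$. It varies on at most $Cr^2$ edges of $G$, so
$\|\cE_0(\phi)\|_2\le Cb$. By Lemma~\ref{L:loss}(a),
\begin{equation}\label{E:apriori}
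\|\kappa_n(x,r)\|_2\le Cb\qquad\text{for all }n,\ x\text{ and }r\ge1 .
\end{equation}

\subsection{Test functions}

Deterministic test functions in Lemma~\ref{L:loss}(b) have energy $O(b)$, and
using them would give $\xi\le e^{Cb^2}$. To reach $e^{Cb}$ we build test
functions that take advantage of the conductance already lost.

Fix $m\ge0$. For $p\in\cZ_m$ let $\phi_p$ be a minimizer for $\kappa_m(p,r_m)$.
Since $\sum_p\phi_p\ge1$, we may define
\[
\chi_p=\frac{\phi_p}{\sum_{p'}\phi_{p'}},\qquad
\Pi F=\sum_{p\in\cZ_m}F(p)\chi_p .
\]
The operator $\Pi$ is linear and $\cF_m$-measurable. The value $\Pi F(y)$ is a
convex combination of values of $F$ on $B(y,5r_m)$. For $n>m$ put
\[
\Lambda_{m,n}=1+\sigma_m+b\,20^{m-n}.
\]

\begin{lemma}\label{L:test}
Let $n>m$ and $t=r_n$, and suppose $B(z,8t)\subset U_*$. Let $F:V\to[-1,1]$ be
deterministic, vanish outside $B(z,6t)$, and have Lipschitz constant at most
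$L/t$, where $L\ge1$. Then $\|\cE_n(\Pi F)\|_2\le CL^2\Lambda_{m,n}$.
\end{lemma}

\begin{proof}
Let $\{i,j\}$ be an edge of network $m$. Then
\[
\Pi F(i)-\Pi F(j)=\sum_p\big(F(p)-F(i)\big)\big(\chi_p(i)-\chi_p(j)\big).
\]
Only the points $p\in B(i,6r_m)$ can have $\phi_p(i)\ne0$ or $\phi_p(j)\ne0$,
and there are at most $C$ of them. Since $\sum_p\phi_p\ge1$, we have
$\sum_p|\chi_p(i)-\chi_p(j)|\le2\sum_p|\phi_p(i)-\phi_p(j)|$. Both $\Pi F(i)$
and $\Pi F(j)$ vanish unless one of these points is in $B(z,6t)$, and in that
case all of them are in $\cP=\cZ_m\cap B(z,7t)$. Squaring and summing over the
edges gives
\begin{equation}\label{E:glue}
\cE_m(\Pi F)\le CL^2(r_m/t)^2\sum_{p\in\cP}\kappa_m(p,r_m).
\end{equation}

For $p\in\cP$ the pair $(p,r_m)$ is admissible, so each term of this sum has
mean at most $\sigma_m$. By \eqref{E:range}, $\kappa_m(p,r_m)$ is determined by
the data in $B(p,6r_m)$ and by the set $S_m\cap B(p,6r_m)$. That set is
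determined by the labels in $B(p,8r_m)$. Hence two terms are independent when
their centers are more than $17r_m$ apart. By \eqref{E:apriori}, the variance
of the sum is at most $Cb^2|\cP|$. As $|\cP|\le C(t/r_m)^2$, \eqref{E:glue}
yields
\[
\|\cE_m(\Pi F)\|_2\le CL^2(\sigma_m+b\,r_m/t).
\]
By Lemma~\ref{L:loss}(a), applied to the removal of $S_n\setminus S_m$ from
network $m$, passing from $\cE_m$ to $\cE_n$ adds at most $8$ to this norm.
\end{proof}

\subsection{The loss at one scale}

\begin{lemma}\label{L:step}
Let $n>m$, and let $(x,r)$ be admissible with $r\ge r_{n+1}$. Then
\[
\E\kappa_{n+1}(x,r)\le\E\kappa_n(x,r)
-c\left(\frac{\E\kappa_n(x,r)}{\Lambda_{m,n}}\right)^2 .
\]
\end{lemma}

\begin{proof}
Write $t=r_n$ and $\kappa_n=\kappa_n(x,r)$, and let $h$ be a minimizer for
$\kappa_n$. Brackets and sums over $i$ refer to network $n$. For $z\in\cZ_n$ let
\[
U_z=\big(U_*\cap B(z,8t)\big)\setminus S_n,\qquad
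\delta_z=\cE_n(h)-\E\big[\cE_n^{U_z}(h)\bigm|\cF_n\big]\ge0 .
\]
No edge of network $n$ joins the sets $U_z$ of two selected points. So the
change in the energy of $h$ when they are all removed is the sum of the changes
caused by each one alone. The selection is independent of $\cF_n$ and of
$\beta$, and $\kappa_{n+1}\le\cE_{n+1}(h)$. Therefore
\begin{equation}\label{E:drop}
\E\kappa_{n+1}\le\E\kappa_n-c\,\E\sum_{z\in\cZ_n}\delta_z .
\end{equation}

To bound the $\delta_z$ from below, we write $\kappa_n$ as a sum of local terms.
Let
\[
\Phi=\min\Big\{1,\Big(2-\frac{\rho(x,\cdot)}{2r}\Big)_+\Big\},\qquad g=\Pi\Phi.
\]
The function $g-h$ vanishes outside $U(x,r)$, and $h$ is harmonic inside. Hence
$\cE_n(h,g)=\kappa_n$.

For $z\in\cZ_n$ let $\psi_z=(2-\rho(z,\cdot)/t)_+$,
$F_z=\psi_z/\sum_{z'}\psi_{z'}$ and $f_z=\Pi F_z$. The denominator is at least
$1$ and has at most $C$ non-zero terms at each vertex, so $F_z$ has Lipschitz
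constant at most $C/t$. We have $\sum_zf_z=1$, and $f_z$ vanishes outside
$B(z,3t)$. Thus
\begin{equation}\label{E:split}
2\kappa_n=\sum_{z\in\cZ_n}\sum_if_z(i)\,[h,g](i),
\end{equation}
and the inner sum involves $g$ only on $B(z,4t)$.

Let $\cY$ be the set of $z\in\cZ_n$ for which $\Phi$ is not constant on
$B(z,5t)$. For $z\notin\cY$ the function $g$ is constant on $B(z,4t)$, so $z$
does not contribute to \eqref{E:split}. For $z\in\cY$ we have
$2r-5t<\rho(x,z)<4r+5t$. Since $r\ge20t$, it follows that
\[
B(z,8t)\subset U(x,r)\subset U_*\quad\text{for }z\in\cY,
\qquad\text{and}\qquad |\cY|\le C(r/t)^2 .
\]
For $z\in\cY$ we localize $g$ by setting
\[
\Phi_z=\frac r{3t}\,\big(\Phi-\Phi(z)\big)
\min\Big\{1,\Big(6-\frac{\rho(z,\cdot)}t\Big)_+\Big\},\qquad g_z=\Pi\Phi_z .
\]
Then $|\Phi_z|\le1$, the Lipschitz constant of $\Phi_z$ is at most $2/t$, and
$\Phi_z$ vanishes outside $B(z,6t)$. The function $g_z$ vanishes outside
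$B(z,7t)$, and on $B(z,4t)$ it equals $\frac r{3t}(g-\Phi(z))$.

We may now apply Lemma~\ref{L:loss}(b) to $f_z$, $g_z$ and $h$, with the set
$U_z$, conditionally on $\cF_n$. With \eqref{E:split} this gives
\[
2\kappa_n=\frac{3t}r\sum_{z\in\cY}\sum_if_z(i)\,[h,g_z](i)
\le\frac{Ct}r\sum_{z\in\cY}\sqrt{\delta_z}\,\big(1+\cE_n(f_z)+\cE_n(g_z)\big).
\]
Take expectations, and use Cauchy--Schwarz and Lemma~\ref{L:test}:
\[
\E\kappa_n\le\frac{Ct}r\,|\cY|^{1/2}\Lambda_{m,n}
\Big(\E\sum_z\delta_z\Big)^{1/2}
\le C\Lambda_{m,n}\Big(\E\sum_z\delta_z\Big)^{1/2}.
\]
The powers of $r/t$ cancel because the dimension is at most two. Substituting
into \eqref{E:drop} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:annulus}]
Let $d=1+\lceil\log_{20}b\rceil$, so that $\Lambda_{m,n}\le2+\sigma_m$ for
$n\ge m+d$. If positive numbers satisfy $y_{n+1}\le y_n-\alpha y_n^2$ with
$\alpha>0$, then $1/y_{n+1}\ge1/y_n+\alpha$. Applying Lemma~\ref{L:step} for
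$k$ consecutive values of $n$, starting from $m+d$, we find
\begin{equation}\label{E:recursion}
\sigma_{m+d+k}\le\frac{C_1(1+\sigma_m)^2}k
\qquad\text{for all }m\ge0,\ k\ge1 ,
\end{equation}
where $C_1$ depends only on $K$.

If $\sigma_m\le2^j$ with $j\ge1$, then the choice $k=\lceil8C_12^j\rceil$ gives
$\sigma_{m+d+k}\le2^{j-1}$. By \eqref{E:apriori}, we can start from $m=0$ and an
exponent $j_0$ with $2^{j_0}\le Cb$. We reach $\sigma_m\le1$ at an index
\[
m\le\sum_{j=1}^{j_0}(d+1+8C_12^j)\le Cb .
\]
One more use of \eqref{E:recursion}, with $k=\lceil4C_1/\eps\rceil$, gives
$\sigma_n\le\eps$ for some $n\le C(b+1/\eps)$. None of the constants depends on
$o$ or $R$, so the lemma follows from \eqref{E:wsigma}.
\end{proof}

\section{Positive Recurrence in Two Dimensions}\label{S:infinite}

We pass to infinite graphs by approximation, as in \cite{ACK}. The construction
in the next two paragraphs works on any connected graph of bounded degree.

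Let $G_k$ be the subgraph induced on the vertices within graph distance $k$ of
$v_0$, and let $u^{(k)}$ be its field. On $G_k$ the vector $He^{u^{(k)}}$ is a
positive multiple of $\delta_{v_0}$. Hence
$J_{ij}\exp(u^{(k)}_j-u^{(k)}_i)\le\beta_i$ for all neighbors $i,j$. The law of
$\beta_i$ does not depend on $k$ once $k$ is large. Since $u^{(k)}_{v_0}=0$, each
$u^{(k)}_x$ is tight in $\R$. Let $(J,u)$ be a subsequential limit in law of
$(J,u^{(k)})$, in the product topology.

Fix a finite path starting at $v_0$. Given $J$, the probability that the jump
chain begins with this path is the same on $G_k$ and on $G$ for large $k$. The
probability that the walk in the conductances $\hW$ begins with it is a bounded
continuous function of finitely many coordinates of $(J,u)$. Testing against
bounded continuous functions of $J$, we conclude that, given $J$, the jump chain
on $G$ has the law of the walk in the random conductances $\hW$. In the same
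way, Gamma rates give the LRRW on $G$.

\begin{proof}[Proof of Theorem~\ref{T:VRJP}]
The graphs $G_k$ are at most two dimensional with the same constant as $G$. By
\S\ref{S:finite}, \eqref{E:ward} and Fatou's lemma, $u$ satisfies
\eqref{E:main} and $\E e^{u_y}\le1$. For $e=\{x,y\}$, H\"older's inequality
gives
\begin{equation}\label{E:edge}
\E\hW_e^{1/4}\le(\E J_e)^{1/4}(\E e^{u_x/2})^{1/2}(\E e^{u_y})^{1/4}
\le2b^{1/4}e^{-\rho(v_0,x)/2\xi}.
\end{equation}
Balls grow at most quadratically, so $\sum_e\hW_e^{1/4}$ has finite mean. Hence
$\sum_e\hW_e<\infty$ a.s.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:rec} and~\ref{T:decay}]
Take independent rates with laws $\mathrm{Gamma}(a_e,1)$, where $a_e\le a$. Then
$\E J_e^2=a_e(a_e+1)$, so Theorem~\ref{T:VRJP} applies with $b=1+a$. Since
$W=\hW/\hW_{v_0}$, this proves Theorem~\ref{T:rec}.

For Theorem~\ref{T:decay} we have to account for the normalization. By Fatou's
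lemma we may assume that $G$ is finite. Multiply \eqref{E:density} by the
density of $J$, and change variables from $(J,u)$ to $(\hW,u)$. The joint
density with respect to $du\prod_ed\hW_e/\hW_e$ is proportional to
\[
\Big(\sum_{\mathcal T}\prod_{e\in\mathcal T}\hW_e\Big)^{1/2}
\prod_e\hW_e^{a_e}\,
\prod_i\exp\Big(-(a_i+1)u_i-\tfrac12\hW_ie^{-2u_i}\Big).
\]
For $i\ne v_0$, the integral over $u_i$ is a constant times
$\hW_i^{-(a_i+1)/2}$. What remains is $e^{-\hW_{v_0}/2}$ times a function that is
homogeneous of degree
\[
\frac{|V|-1}2+\sum_ea_e-\sum_{i\ne v_0}\frac{a_i+1}2=\frac{a_{v_0}}2 .
\]
(This is the derivation of the magic formula in \cite{STZ}.) So $\hW_{v_0}/2$
has law $\mathrm{Gamma}(a_{v_0}/2,1)$ and is independent of $W$. Thus
$\E W_e^{1/4}=\E\hW_e^{1/4}/\E\hW_{v_0}^{1/4}$, where the denominator depends
only on $a_{v_0}$. The theorem follows from \eqref{E:edge}.
\end{proof}

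\subsection{The displacement of the walk}

\begin{corollary}\label{C:disp}
In the setting of Theorem~\ref{T:decay}, there is a constant
$C'=C'(K,a,a_{v_0})$ such that
\[
\sup_n\P\big(\rho(v_0,X_n)>r\big)\le C'e^{-r/2\xi}\qquad\text{for all }r>0 .
\]
Almost surely, $\rho(v_0,X_n)\le3\xi\log n$ for all large $n$.
\end{corollary}

\begin{proof}
By reversibility and $W_{v_0}=1$,
\[
\P(X_n=x\mid W)\le\min\{1,W_x\}\le\sum_{e\ni x}W_e^{1/4}.
\]
Take expectations and sum over $x\notin B(v_0,r)$. The second claim follows by
Borel--Cantelli.
\end{proof}

\section{The Optimal Threshold on Bounded Degree Graphs}\label{S:degree}

This section uses only \S\ref{S:remove} and the limiting construction of
\S\ref{S:infinite}. The rates are independent with laws
$\mathrm{Gamma}(a_e,1)$.

\begin{lemma}\label{L:saw}
On any finite connected graph,
$\E e^{u_x/2}\le\sum_\gamma\prod_{e\in\gamma}\lambda(a_e)$, where $\gamma$ runs
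over the simple paths from $v_0$ to $x$.
\end{lemma}

\begin{proof}
For a simple path $\gamma=(\gamma_0,\dots,\gamma_n)$ with edges
$e_1,\dots,e_n$, let $V_k=V\setminus\{\gamma_0,\dots,\gamma_{k-1}\}$ and
$T_k=H_{V_k}^{-1}(\gamma_k,\gamma_k)$. Grouping the paths from $v_0$ to $x$ by
their loop erasure gives
\[
e^{u_x}=\sum_\gamma\prod_{k=1}^{n}J_{e_k}T_k .
\]
Fix $\gamma$ and condition on $J$. The variable $T_k$ is a function of $\beta$
on $V_k$, and $1/T_k$ is the diagonal entry at $\gamma_k$ after $V_{k+1}$ is
removed. By Lemma~\ref{L:basic}, given $\beta$ on $V_{k+1}$, it follows that
$T_k$ has the law of the first zero $\tau(D)$ of $1+\mathsf B_t-Dt$, for some
$D\ge J_{e_k}$. Clearly $\tau(D)\le\tau(J_{e_k})$. Integrate
$T_1,\dots,T_n$ in this order, and then the rates. This gives
\[
\E\prod_k(J_{e_k}T_k)^{1/2}\le\prod_k\E Y_{e_k}^{1/2},\qquad
Y_e=J_e\,\tau(J_e),
\]
where $\mathsf B$ is independent of $J$.

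Given $J_e$, the density of $Y_e$ is
$(J_e/2\pi y^3)^{1/2}e^{-J_e(y-1)^2/2y}$. After averaging over $J_e$ it is
proportional to $y^{a_e-1}(1+y^2)^{-a_e-1/2}$. A beta integral now shows that
\begin{equation}\label{E:beta}
\E Y_e^{2s}=\frac{\Gamma(\frac{a_e}2+s)\,\Gamma(\frac{a_e+1}2-s)}
{\Gamma(\frac{a_e}2)\,\Gamma(\frac{a_e+1}2)},
\qquad 0\le s<\frac{a_e+1}2 .
\end{equation}
At $s=1/4$ this equals $\lambda(a_e)$. The lemma follows from the subadditivity
of the square root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:degree}]
Let $a=\sup_ea_e$, and choose $\theta>1$ with $\theta(K-1)\lambda(a)<1$. There
are at most $K(K-1)^{n-1}$ simple paths of length $n\ge1$ from $v_0$. By
Lemma~\ref{L:saw} and Fatou's lemma, the limiting field satisfies
\[
\E\sum_x\theta^{\dist(v_0,x)}e^{u_x/2}<\infty .
\]
Hence $\sum_x\theta^{\dist(v_0,x)}e^{2u_x}<\infty$ a.s. The rates have uniform
exponential tails, and balls grow at most exponentially. By Borel--Cantelli,
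a.s.\ $\sum_yJ_{xy}\le\theta^{\dist(v_0,x)}$ for all but finitely many $x$.
Since $\hW_{xy}\le J_{xy}(e^{2u_x}+e^{2u_y})$, the conductances are summable.

For optimality, consider the $K$-regular tree with constant initial weight $a$.
There, the ratio of the conductance of an edge to that of its parent edge has
the law of $Y_e^2$, and the walk is transient if
$(K-1)\min_{0\le s\le1}\E Y_e^{2s}>1$ \cite{Pem,LP}. The right side of
\eqref{E:beta} is convex in $s$ and symmetric about $1/4$, and the moment is
infinite for $s\ge(a+1)/2$. So the minimum is $\lambda(a)$, and the walk is
transient for every $a>a^*(K)$.
\end{proof}

\end{document}
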